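\documentclass[10pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\V}{\operatorname{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
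\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ZZ}{\mathbb{Z}}

\newenvironment{prf}[1][Proof]{\begin{proof}[\bf #1]}{\end{proof}}

\begin{document}

\title[Cofiniteness and Coherent Completeness]
{Cofiniteness and Coherent Completeness of Reductive Quotient Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Adequate moduli space; coherent completeness; cofinite module; formal GAGA; rational cohomology; reductive group.}

\begin{abstract}
Let $G$ be a geometrically reductive linear group over a noetherian ring $k$, acting on a finitely generated $k$-algebra $A$, and let $I$ be a $G$-stable ideal of $A$. We prove that the stack $[\Spec(A)/G]$ is coherently complete along $I$ if and only if the invariant ring $A^{G}$ is complete with respect to $I\cap A^{G}$. There is no restriction on the characteristic. This proves a conjecture of Alper, Hall and Lim. We deduce Grothendieck's existence theorem for stacks which have a proper adequate moduli space and are \'etale locally of the above form over it.
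\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In what follows, rings are commutative, $k$ is a noetherian ring, and $G$ is a \textit{geometrically reductive linear group} over $k$. By this we mean a flat closed subgroup scheme of some $\GL_{N,k}$ such that $\GL_{N,k}/G$ is affine. Reductive groups over a field, connected or not, and reductive group schemes over a complete local ring are of this kind; see \cite[Section 9]{Al}.

Grothendieck's existence theorem of 1961 states that, on a proper scheme over an adically complete noetherian ring, every formal coherent sheaf is algebraic; see \cite[Th\'eor\`eme 5.1.4]{Gr}. Certain stacks which are not even separated behave in the same way. Let $\cX$ be a noetherian algebraic stack, $\cZ$ a closed substack with ideal $\cI$, and $\cX_{m}$ the closed substack defined by $\cI^{m}$. One calls $\cX$ \textit{coherently complete along} $\cZ$, or along $\cI$, if the functor
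$$\Coh(\cX)\longrightarrow \varprojlim_{m}\Coh(\cX_{m})$$
is an equivalence. Alper, Hall and Rydh \cite{AHR1} established this property for quotients of affine schemes by linearly reductive groups, and built their \'etale slice theorem for stacks on it. In positive or mixed characteristic, linear reductivity already fails for $\GL_{2}$. With a local structure theory in these characteristics in view, Alper, Hall and Lim \cite{AHL} made the following conjecture.

\begin{conjecture} \label{1.1}
Let a reductive group $G$ act on $\Spec(A)$, where $A^{G}$ is a complete noetherian local ring and $A$ is of finite type over $A^{G}$. Then $[\Spec(A)/G]$ is coherently complete along its unique closed point.
\end{conjecture}

It has a natural global companion.

\begin{question} \label{1.2}
Does the existence theorem hold, in every characteristic, for the stacks of semistable points that occur in projective geometric invariant theory?
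\end{question}

The following well-known example shows that finiteness of coherent cohomology is not enough for such statements.

\begin{example} \label{1.3}
Let the additive group $\mathbb{G}_{a}$, with coordinate $x$, act trivially on $A=\mathbb{Q}[[u]]$. Every finitely generated representation over $A$ has finitely generated cohomology. The polynomials $\exp(ux)\in (A/u^{m}A)[x]$ define a compatible system of representations of rank one. An algebraization would be free of rank one over $A$. Since $A$ is reduced, $\mathbb{G}_{a}$ has no nontrivial character over $A$, so there is no algebraization.
\end{example}

To our knowledge, the cases of Conjecture \ref{1.1} settled so far are the following.

\begin{theorem} \label{1.4}
Conjecture \ref{1.1} holds for a reductive group $G$ over a field, provided that
\begin{enumerate}
\item[(i)] $G$ is linearly reductive, or
\item[(ii)] $A^{G}$ is artinian, or
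\item[(iii)] $G$ acts trivially on $A$.
\end{enumerate}
\end{theorem}

Case (i) is \cite[Theorem 1.3]{AHR1}; it strengthens the main result of \cite{GZB}, and is generalized in \cite{AHR2}. Cases (ii) and (iii) are proved in \cite{AHL}; for (iii), compare \cite{HLP}. The theorem on formal functions in this setting is also due to \cite{AHL}. What has been missing is a way to produce enough invariant sections of a formal sheaf when the functor of invariants is not exact.

We produce them by a method that can be phrased in the language of cofinite modules. In \cite[Section 3]{DFT}, Divaani-Aazar, Faridian and Tousi encode a family of finiteness conditions, indexed by a directed set of ideals, as a chain condition on one cohomology module in each degree. They obtain the chain condition from Matlis duality and Melkersson's criterion, and they also test Ext-finiteness on the kernel and the cokernel of a single element. Our argument has a similar shape, with a directed system of representations, whose limit is $k[G]$, in place of the directed set of ideals. The obstructions to lifting sections, for all these representations together, then lie in a single module. This module is Ext-finite with respect to a principal ideal, and the dual of Melkersson's criterion shows that it is noetherian. The resulting bound on the obstructions does not depend on the representation, and it leads to our two main results; see Theorems \ref{3.8} and \ref{4.3}.

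\begin{theorem} \label{1.5}
Let $G$ act on a finitely generated $k$-algebra $A$, and let $I$ be a $G$-stable ideal of $A$. Then $[\Spec(A)/G]$ is coherently complete along $I$ if and only if $A^{G}$ is $(I\cap A^{G})$-adically complete. In particular, Conjecture \ref{1.1} is true.
\end{theorem}

\begin{theorem} \label{1.6}
Let $R$ be a noetherian ring which is complete with respect to an ideal $\fa$, let $T$ be a proper algebraic space over $R$, and let $\pi:\cX\rightarrow T$ be a morphism of algebraic stacks. Suppose that, \'etale locally on $T$, the morphism $\pi$ has the form $[\Spec(A)/\GL_{N}]\rightarrow \Spec(A^{\GL_{N}})$ with $A$ of finite type over $A^{\GL_{N}}$. Then $\cX$ is coherently complete along every closed substack $\cZ$ with $\pi(|\cZ|)=|T\otimes_{R}R/\fa|$.
\end{theorem}

\section{Preliminaries}

This section fixes the terminology and records the finiteness theorem on which we rely. Our references are \cite{Ja} for representations and \cite{LMB} for stacks. Unadorned tensor products are taken over $k$.

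A $G$-\textit{module} is a comodule over $k[G]$, and a $G$-\textit{algebra} is a $k$-algebra with a $G$-module structure for which $G$ acts by algebra automorphisms. Given a $G$-algebra $A$, an $(A,G)$-\textit{module} is an $A$-module with a compatible $G$-module structure. We call it \textit{finite} if it is finitely generated over $A$. For noetherian $A$, the finite $(A,G)$-modules are the coherent sheaves on $[\Spec(A)/G]$.

The cohomology $H^{i}(G,P)$ of a $G$-module $P$ is computed by the Hochschild complex $C(G,P)$, whose terms are
$$C^{i}(G,P)=P\otimes k[G]^{\otimes i}, \qquad i\geq 0.$$
As $G$ is flat, the functor $C(G,-)$ is exact. The functor $(-)^{G}=H^{0}(G,-)$ commutes with direct sums and filtered colimits. On $(A,G)$-modules, it also commutes with flat base change over $A^{G}$.

\begin{theorem} \label{2.1}
Let $G=\GL_{N,k}$, let $A$ be a $G$-algebra of finite type over $k$, and let $P$ be a finite $(A,G)$-module. Then:
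\begin{enumerate}
\item[(i)] $A^{G}$ is of finite type over $k$.
\item[(ii)] $H^{i}(G,P)$ is a finitely generated $A^{G}$-module for each $i\geq 0$.
\end{enumerate}
\end{theorem}

Over an arbitrary noetherian ring, (i) is proved by Franjou and van der Kallen in \cite{FK}. Part (ii) is due to Touz\'e and van der Kallen \cite{TK} over a field, and to van der Kallen \cite[Theorem 10.5]{Ka} in general. The statement for a module $P$ follows from the one for algebras, applied to the square-zero extension $A\oplus P$.

\begin{definition} \label{2.2}
Let $\cI$ be a coherent ideal on a noetherian algebraic stack $\cX$. A \textit{formal module} along $\cI$ is an inverse system $M=(M_{m})_{m\geq 1}$ in $\Coh(\cX)$ whose transition maps induce isomorphisms $M_{m+1}/\cI^{m}M_{m+1}\cong M_{m}$. The \textit{completion} of $E\in\Coh(\cX)$ is the formal module $E^{\wedge}:=(E/\cI^{m}E)_{m\geq 1}$.
\end{definition}

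The formal modules make up the category $\varprojlim \Coh(\cX_{m})$, in which cokernels are formed termwise. A morphism $M\rightarrow M'$ is \textit{surjective} if every $M_{m}\rightarrow M'_{m}$ is so. By Nakayama's lemma for nilpotent ideals, it is enough to check this for $m=1$. We include the proof of the following standard reduction.

\begin{lemma} \label{2.3}
Suppose that the completion functor on $\Coh(\cX)$ is fully faithful, and that every formal module $M$ admits a surjection $E^{\wedge}\rightarrow M$ with $E\in \Coh(\cX)$. Then $\cX$ is coherently complete along $\cI$.
\end{lemma}

\begin{prf}
Choose a surjection $E^{\wedge}\rightarrow M$, and set $J_{j}:=\ker(E/\cI^{j}E\rightarrow M_{j})$. Pull back to a smooth affine cover $\Spec(B)\rightarrow \cX$, on which $\cI$ is given by an ideal $I$. Taking inverse limits, we get a surjection $\widehat{E}\rightarrow \widehat{M}$ of finitely generated modules over the $I$-adic completion of $B$. If $\widehat{K}$ is its kernel, then $J_{j}$ pulls back to $\widehat{K}/(\widehat{K}\cap I^{j}\widehat{E})$. The Artin-Rees lemma gives an $e\geq 0$ with $\widehat{K}\cap I^{m+e}\widehat{E}\subseteq I^{m}\widehat{K}$ for all $m$. Hence the sheaf
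$$K_{m}:=J_{m+e}/\cI^{m}J_{m+e}$$
pulls back to $\widehat{K}/I^{m}\widehat{K}$. So $K=(K_{m})$ is a formal module, and $K\rightarrow E^{\wedge}\rightarrow M\rightarrow 0$ is termwise exact.

Now choose a surjection $F^{\wedge}\rightarrow K$. The composite $F^{\wedge}\rightarrow E^{\wedge}$ is the completion of a morphism $F\rightarrow E$, and $M$ is the completion of the cokernel of this morphism.
\end{prf}

We turn to cofiniteness. Let $\fb$ be an ideal of a noetherian ring $S$. As in \cite{DFT}, an $S$-module $L$ is $\fb$-\textit{Ext-finite} if all the modules $\Ext^{i}_{S}(S/\fb,L)$ are finitely generated. If moreover $\Supp_{S}(L)\subseteq \V(\fb)$, then $L$ is $\fb$-\textit{cofinite} in the sense of Hartshorne \cite{Ha}. For a nonzerodivisor $u$ of $S$, the module $L$ is $(u)$-Ext-finite exactly when $(0:_{L}u)$ and $L/uL$ are finitely generated.

\begin{definition} \label{2.4}
Let $S$ be a $\ZZ^{2}$-graded ring and $u\in S$ a homogeneous element. A graded $S$-module $L$ is \textit{degreewise $u$-complete} if the map
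$$L_{\gamma}\longrightarrow \varprojlim_{r}\,(L/u^{r}L)_{\gamma}$$
is bijective for every $\gamma\in\ZZ^{2}$.
\end{definition}

\section{Proof of Theorem 1.5}

Theorem \ref{1.5} is contained in Theorem \ref{3.8} below. The two hypotheses of Lemma \ref{2.3} are verified in Lemmas \ref{3.6} and \ref{3.7}. Both rest on Lemma \ref{3.5}, which is obtained from Lemmas \ref{3.1}, \ref{3.2} and \ref{3.4}.

In the first two lemmas, $S$ is a noetherian $\ZZ^{2}$-graded ring, $u\in S$ is a homogeneous nonzerodivisor, and $X$ is a cochain complex of graded $S$-modules with differential $\partial$ of degree $(0,0)$. We consider the condition:
\begin{enumerate}
\item[$(\ast)$] $u$ acts injectively on every term of $X$, and $H^{i}(X/uX)$ is finitely generated over $S$ for all $i$.
\end{enumerate}
Given its first half, the second half of $(\ast)$ says that ${\bf R}\Hom_{S}(S/uS,X)$ has finitely generated cohomology. Equivalently, ${\bf R}\Gamma_{(u)}(X)$ is a $\V(u)$-cofinite complex in the sense of \cite[Definition 2.1]{DFT}.

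\begin{lemma} \label{3.1}
If $X$ satisfies $(\ast)$, then $H^{i}(X)$ is $(u)$-Ext-finite for all $i$.
\end{lemma}

\begin{prf}
Set $L:=H^{i}(X)$. By the cohomology sequence of $0\rightarrow X\xrightarrow{u} X\rightarrow X/uX\rightarrow 0$, the module $L/uL$ embeds in $H^{i}(X/uX)$, and $(0:_{L}u)$ is a quotient of $H^{i-1}(X/uX)$.
\end{prf}

Melkersson's criterion \cite[Theorem 1.3]{Me} says that a $\fb$-torsion module $L$ is artinian as soon as $(0:_{L}\fb)$ is. We need its dual, the complete Nakayama lemma, in a graded form for complexes. It is closely related to Grothendieck's finiteness criterion \cite[Chapitre 0, 13.7.7]{Gr}.

\begin{lemma} \label{3.2}
Suppose that $X$ satisfies $(\ast)$, and that $S$ and all the terms of $X$ are degreewise $u$-complete. Then $H^{i}(X)$ is a finitely generated $S$-module for all $i$.
\end{lemma}

\begin{prf}
Set $L:=H^{i}(X)$. By Lemma \ref{3.1}, there are homogeneous cocycles $x_{1},\dots,x_{q}$ whose classes generate $L/uL$. Let $x=x^{(0)}$ be any homogeneous cocycle in $X^{i}$. Recursively, we find homogeneous elements $s_{j}^{(l)}\in S$ and $y^{(l)}\in X^{i-1}$, and homogeneous cocycles $x^{(l+1)}\in X^{i}$, such that
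$$x^{(l)}=\sum_{j=1}^{q}s_{j}^{(l)}x_{j}+\partial y^{(l)}+ux^{(l+1)},$$
all the summands having the same degree. For each $r\geq 1$, this gives
$$x=\sum_{j=1}^{q}\Big(\sum_{l<r}u^{l}s_{j}^{(l)}\Big)x_{j}+\partial\Big(\sum_{l<r}u^{l}y^{(l)}\Big)+u^{r}x^{(r)}.$$
The degrees of $u^{l}s_{j}^{(l)}$ and $u^{l}y^{(l)}$ do not depend on $l$. By completeness, there are homogeneous elements $s_{j}\in S$ and $y\in X^{i-1}$ that are congruent to the bracketed sums modulo $u^{r}$ for every $r$. The homogeneous element $x-\sum_{j}s_{j}x_{j}-\partial y$ then lies in every $u^{r}X^{i}$, so it is zero. Thus the classes of $x_{1},\dots,x_{q}$ generate $L$.
\end{prf}

From here to the end of the proof of Lemma \ref{3.7}, we let $G=\GL_{N,k}$. We introduce the directed system of representations mentioned in the introduction. Let ${\bf x}=(x_{ij})$ be an $N\times N$ matrix of variables, and set
$$Q:=k[t,w,x_{ij}]/(t^{N+1}-w\det {\bf x})=\bigoplus_{n\geq 0}Q_{n},$$
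with all variables of degree one. We let $g\in G$ act by the substitution
$${\bf x}\mapsto g^{-1}{\bf x},\qquad w\mapsto \det(g)\,w,\qquad t\mapsto t.$$
Then $Q$ is a graded $G$-algebra of finite type, defined over $\ZZ$, with $Q_{0}=k$. Each $Q_{n}$ is a free $k$-module of finite rank, because the relation is monic in $t$. We write $Q_{n}^{\ast}$ for the dual representation. Observe that
$$\varinjlim\big(Q_{0}\xrightarrow{t}Q_{1}\xrightarrow{t}\cdots\big)\cong Q/(t-1)Q\cong k[G],$$
where $G$ acts on $k[G]$ by left translation. Filtrations of this sort, and their Rees algebras, are a familiar tool in invariant theory; see for instance \cite{Gs}.

\begin{lemma} \label{3.3}
Let $P$ be a $G$-module and $v\in P$. Then there are an $n\geq 0$ and an element $\sigma\in (P\otimes Q_{n})^{G}=\Hom_{G}(Q_{n}^{\ast},P)$ such that $v$ lies in the image of $\sigma:Q_{n}^{\ast}\rightarrow P$.
\end{lemma}

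\begin{prf}
The orbit map $h\mapsto hv$ is an element of $P\otimes k[G]$. It is invariant for the diagonal action, since $g\big((g^{-1}h)v\big)=hv$. As invariants commute with filtered colimits, it comes from some $\sigma\in (P\otimes Q_{n})^{G}$. Let $\varepsilon\in Q_{n}^{\ast}$ be evaluation at the point where $t=w=1$ and ${\bf x}$ is the identity matrix. Then $\sigma(\varepsilon)=v$.
\end{prf}

In the next four lemmas, $A$ is a $G$-algebra of finite type over $k$, $I$ is a $G$-stable ideal of $A$, and
$$R:=A^{G},\qquad \fa:=I\cap R.$$
We assume that $R$ is $\fa$-adically complete. With the convention $I^{m}=A$ for $m\leq 0$, we set
$$\widetilde{A}:=\bigoplus_{m\in\ZZ}I^{m}z^{m}\subseteq A[z,z^{-1}],\qquad S:=(\widetilde{A}\otimes Q)^{G},\qquad u:=z^{-1}.$$
The ring $S$ is noetherian by Theorem \ref{2.1} (i). It is $\ZZ^{2}$-graded, with
$$S_{m,n}=(I^{m}\otimes Q_{n})^{G},\qquad S_{0,0}=R,\qquad S_{1,0}=\fa.$$
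The element $u\in S$ has degree $(-1,0)$. It acts by the inclusions $S_{m+1,n}\subseteq S_{m,n}$, so it is a nonzerodivisor.

\begin{lemma} \label{3.4}
The ring $S$ is degreewise $u$-complete.
\end{lemma}

\begin{prf}
Fix $(m,n)$. By Theorem \ref{2.1} (ii), $S_{m,n}$ is a finitely generated $R$-module, and so it is $\fa$-adically complete. We have $(u^{r}S)_{m,n}=S_{m+r,n}$ and $\fa^{r}S_{m,n}\subseteq S_{m+r,n}$. It remains to show that, for each $q$, one has $S_{m+r,n}\subseteq \fa^{q}S_{m,n}$ for large $r$.

Apply Theorem \ref{2.1} to the Rees algebra $\bigoplus_{l\geq 0}I^{l}$ and its finite module $\bigoplus_{r\geq 0}I^{m+r}\otimes Q_{n}$. It shows that the $R$-algebra $\bigoplus_{l\geq 0}(I^{l})^{G}$ is generated by homogeneous elements of degrees between $1$ and some $d$, and that its module $\bigoplus_{r\geq 0}S_{m+r,n}$ is generated in degrees $r\leq e$ for some $e$. A monomial of degree at least $qd$ in the algebra generators has at least $q$ factors, each of which belongs to $\fa$. Therefore $S_{m+r,n}\subseteq \fa^{q}S_{m,n}$ for $r\geq e+qd$.
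\end{prf}

Let $M=(M_{j})$ be a formal module on $[\Spec(A)/G]$ along $I$, and put $M_{j}=0$ for $j\leq 0$. We attach to it the complex
$$X(M):=\bigoplus_{m\in\ZZ,\ n\geq 0}X_{m,n},\qquad X_{m,n}:=\varprojlim_{j}\,C(G,I^{m}M_{j}\otimes Q_{n}).$$
Multiplication by an element of $S_{m',n'}$ gives $G$-linear maps $I^{m}M_{j}\otimes Q_{n}\rightarrow I^{m+m'}M_{j}\otimes Q_{n+n'}$, compatible as $j$ varies. This makes $X(M)$ a complex of graded $S$-modules, on which $u$ acts by the inclusions $X_{m+1,n}\subseteq X_{m,n}$. Note that
$$H^{0}(X_{0,n})=\varprojlim_{j}\,(M_{j}\otimes Q_{n})^{G}=\Hom\big((A\otimes Q_{n}^{\ast})^{\wedge},M\big).$$

\begin{lemma} \label{3.5}
For every formal module $M$ and every $i\geq 0$, the $S$-module $H^{i}(X(M))$ is finitely generated.
\end{lemma}

\begin{prf}
Let $r\geq 0$. For $j\geq m+r$, there are exact sequences
$$0\rightarrow I^{m+r}M_{j}\rightarrow I^{m}M_{j}\rightarrow I^{m}M_{m+r}\rightarrow 0,$$
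and the left-hand terms form an inverse system with surjective transition maps. Both properties are preserved by the exact functor $C(G,-\otimes Q_{n})$. Passing to the limit over $j$, we obtain
\begin{equation} \label{eq:3.5.1}
X_{m,n}/X_{m+r,n}\cong C(G,I^{m}M_{m+r}\otimes Q_{n}).
\end{equation}
The inverse limit over $r$ of the right-hand side is $X_{m,n}$. Hence the terms of $X(M)$ are degreewise $u$-complete.

Let $\gr(M):=\bigoplus_{m\geq 0}I^{m}M_{m+1}$. This is an $(\widetilde{A},G)$-module which is killed by $u$ and generated by $M_{1}$. So $\gr(M)\otimes Q$ is a finite $(\widetilde{A}\otimes Q,G)$-module. The case $r=1$ of \eqref{eq:3.5.1} gives an isomorphism of $S$-complexes
\begin{equation} \label{eq:3.5.2}
X(M)/uX(M)\cong C(G,\gr(M)\otimes Q).
\end{equation}
By Theorem \ref{2.1} (ii), applied to the algebra $\widetilde{A}\otimes Q$, its cohomology modules are finitely generated over $S$. Thus $X(M)$ satisfies $(\ast)$, and we conclude by Lemmas \ref{3.2} and \ref{3.4}.
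\end{prf}

The next lemma is a case of the theorem on formal functions, for which see \cite{AHL}. In our setting it has a short proof.

\begin{lemma} \label{3.6}
The completion functor is fully faithful on finite $(A,G)$-modules.
\end{lemma}

\begin{prf}
Let $P$ be a finite $(A,G)$-module. We first show that
\begin{equation} \label{eq:3.6.1}
P^{G}\cong \varprojlim_{j}\,(P/I^{j}P)^{G}.
\end{equation}
Set $\widetilde{P}:=\bigoplus_{m\in\ZZ}I^{m}Pz^{m}$ and $Y:=C(G,\widetilde{P}\otimes Q)$. The element $u$ acts injectively on $Y$ and on $X(P^{\wedge})$. By \eqref{eq:3.5.2}, the natural map $Y\rightarrow X(P^{\wedge})$ is an isomorphism modulo $u$. So if $L$ is a cohomology module of its cone, then $L=uL$. Moreover, $L$ is finitely generated over $S$, by Theorem \ref{2.1} (ii) and Lemma \ref{3.5}. Hence $(1-us)L=0$ for some $s\in S$. The annihilator of $L$ is a homogeneous ideal, so we may take $s\in S_{1,0}$. Then $us\in \fa\subseteq R$, and $\fa$ lies in the Jacobson radical of $R$. It follows that $L=0$, so $Y\rightarrow X(P^{\wedge})$ is a quasi-isomorphism. Taking $H^{0}$ in degree $(0,0)$ gives \eqref{eq:3.6.1}.

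Now let $E$ be a finite $(A,G)$-module, and consider the map $\Hom_{A,G}(E,P)\rightarrow \Hom(E^{\wedge},P^{\wedge})$. If $E=A\otimes Q_{n}^{\ast}$, it is bijective by \eqref{eq:3.6.1} applied to $P\otimes Q_{n}$. In general, Lemma \ref{3.3} provides an exact sequence $E_{1}\rightarrow E_{0}\rightarrow E\rightarrow 0$ in which $E_{0}$ and $E_{1}$ are finite direct sums of modules of this form. Both $\Hom_{A,G}(-,P)$ and $\Hom((-)^{\wedge},P^{\wedge})$ carry cokernels to kernels, so the map is bijective for $E$ as well.
\end{prf}

We come to the central step. What matters in it is that the integer $c$ is chosen before the representation $Q_{n}$.

\begin{lemma} \label{3.7}
Every formal module $M$ admits a surjection $(A\otimes W)^{\wedge}\rightarrow M$, where $W$ is a finite direct sum of representations of the form $Q_{n}^{\ast}$.
\end{lemma}

\begin{prf}
The $S$-module $L:=H^{1}(X(M))=\bigoplus_{m,n}H^{1}(X_{m,n})$ is noetherian by Lemma \ref{3.5}. Hence there is an integer $c\geq 0$ such that
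\begin{equation} \label{eq:3.7.1}
(0:_{L}u^{c+1})=(0:_{L}u^{c}).
\end{equation}

Let $v\in M_{1}$, and lift it to $v'\in M_{c+1}$. By Lemma \ref{3.3}, there are $n\geq 0$ and $\sigma\in (M_{c+1}\otimes Q_{n})^{G}$ such that $v'$ lies in the image of $\sigma:Q_{n}^{\ast}\rightarrow M_{c+1}$. According to \eqref{eq:3.5.1}, $\sigma$ is a $0$-cocycle of $X_{0,n}/X_{c+1,n}$. Lift it to a cochain $x\in X^{0}_{0,n}$. Then $\partial x$ is a $1$-cocycle of $X_{c+1,n}$; let $\xi\in L_{c+1,n}$ be its class.

The element $u^{c+1}\xi$ is the class of $\partial x$ in $H^{1}(X_{0,n})$, which is zero. By \eqref{eq:3.7.1}, the element $u^{c}\xi\in H^{1}(X_{1,n})$ is zero too. This means that $\partial x=\partial x'$ for some $x'\in X^{0}_{1,n}$. Consequently,
$$x-x'\in H^{0}(X_{0,n})=\Hom\big((A\otimes Q_{n}^{\ast})^{\wedge},M\big).$$
Since $x'$ maps to zero in $M_{1}\otimes Q_{n}$, the elements $x-x'$ and $\sigma$ have the same image there. So the map $Q_{n}^{\ast}\rightarrow M_{1}$ induced by $x-x'$ has $v$ in its image.

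Let $v$ run through a finite generating set of $M_{1}$, and add up the resulting morphisms. We get a morphism $(A\otimes W)^{\wedge}\rightarrow M$ that is surjective on the first terms, and hence surjective.
\end{prf}

We now return to an arbitrary geometrically reductive linear group $G$, and drop the completeness assumption.

\begin{theorem} \label{3.8}
Let $A$ be a $G$-algebra of finite type over $k$, and $I$ a $G$-stable ideal of $A$. Set $\cX:=[\Spec(A)/G]$, $R:=A^{G}$ and $\fa:=I\cap R$, and let $\widehat{R}$ be the $\fa$-adic completion of $R$. Then:
\begin{enumerate}
\item[(i)] Completion is an equivalence from $\Coh(\cX\otimes_{R}\widehat{R})$ to the category of formal modules on $\cX$ along $I$.
\item[(ii)] $\cX$ is coherently complete along $I$ if and only if $R$ is $\fa$-adically complete.
\item[(iii)] If $R$ is a complete local ring, then $\cX$ is coherently complete along every nonempty closed substack.
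\end{enumerate}
\end{theorem}

\begin{prf}
(i): The contracted product $\GL_{N}\times^{G}\Spec(A)$ is affine and of finite type over the affine scheme $\GL_{N}/G$, and its quotient stack by $\GL_{N}$ is $\cX$. The ring $R$ and the ideal $\fa$ are the global sections of the structure sheaf and of the given ideal sheaf on $\cX$. So we may assume that $G=\GL_{N,k}$. In particular, $R$ is noetherian.

Set $A':=A\otimes_{R}\widehat{R}$. This is a $\GL_{N,\widehat{R}}$-algebra of finite type over the noetherian ring $\widehat{R}$. Flat base change gives $(A')^{G}=\widehat{R}$ and $(IA')^{G}=\fa\widehat{R}$. Since $\fa^{m}\subseteq I^{m}$, we also have $A'/I^{m}A'=A/I^{m}$ for all $m$, so the pairs $(A,I)$ and $(A',IA')$ have the same formal modules. Lemmas \ref{3.6} and \ref{3.7} apply to $(A',IA')$ over the base ring $\widehat{R}$, and Lemma \ref{2.3} gives the assertion.

(ii): If $R=\widehat{R}$, use (i). Conversely, (i) shows that the endomorphism ring of the formal module $A^{\wedge}$ is $\widehat{R}$, while that of the $(A,G)$-module $A$ is $R$. So full faithfulness of completion on $\Coh(\cX)$ forces $R\rightarrow\widehat{R}$ to be bijective.

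(iii): If $I$ is a proper ideal, then so is $\fa$, and a complete noetherian local ring is complete with respect to each of its proper ideals. Now apply (ii).
\end{prf}

Conjecture \ref{1.1} is part (iii), after the group has been base changed to $k=A^{G}$. At a fixed point, part (i) can be read as an equivariant Matlis duality for cofinite modules.

\begin{corollary} \label{3.9}
In the situation of Theorem \ref{3.8}, suppose that $k$ is a field and $A/I=k$. Then
$$P\longmapsto \varinjlim_{m}\Hom_{k}(P/I^{m}P,k)$$
is an anti-equivalence from the finite $(A\otimes_{R}\widehat{R},G)$-modules to the $(A,G)$-modules that are $I$-cofinite over $A$.
\end{corollary}

\begin{prf}
As $I$ is maximal, an $I$-torsion $A$-module $L$ is $I$-cofinite if and only if $(0:_{L}I)$ has finite length. In that case $L$ is artinian, and each $(0:_{L}I^{m})$ is finite-dimensional over $k$. For an $I$-cofinite $(A,G)$-module $L$, the $k$-duals of the modules $(0:_{L}I^{m})$ form a formal module. Conversely, if $M$ is a formal module, then $L:=\varinjlim \Hom_{k}(M_{m},k)$ is $I$-torsion, and $(0:_{L}I^{m})=\Hom_{k}(M_{m},k)$. These constructions are inverse to each other, so the claim follows from Theorem \ref{3.8} (i).
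\end{prf}

The proof of the slice theorem in \cite{AHR1} uses linear reductivity a second time, to make certain deformation problems unobstructed. Our results do not address that step, and so they leave open the problem which motivated \cite{AHL}.

\begin{question} \label{3.10}
Let $\cX$ be an algebraic stack of finite type, with affine diagonal, over an algebraically closed field. Does every closed point with reductive stabilizer have an \'etale neighbourhood of the form $[\Spec(A)/\GL_{N}]$ with the same stabilizer?
\end{question}

\section{Proof of Theorem 1.6}

Theorem \ref{1.6} is restated below as Theorem \ref{4.3}. We derive it from Theorem \ref{3.8} and the classical existence theorem on $T$. The two are linked by Lemma \ref{4.1}, while Lemma \ref{4.2} makes up for the possible lack of global vector bundles.

We keep the notation and the hypotheses of Theorem \ref{1.6}. Formal modules are taken along $\cZ$. For the existence theorem and the theorem on formal functions on the proper algebraic space $T$, see \cite[Chapter V]{Kn}. Together they say that $\Coh(T)\rightarrow\varprojlim_{j}\Coh(T\otimes_{R}R/\fa^{j})$ is an equivalence.

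By a \textit{chart}, we mean an \'etale morphism $U=\Spec(B)\rightarrow T$ such that $\cX_{U}:=\cX\times_{T}U$ is isomorphic over $U$ to $[\Spec(A)/\GL_{N}]$, where $A$ is of finite type over $B=A^{\GL_{N}}$. Finitely many charts cover $T$. An affine scheme that is \'etale over a chart is a chart, by flat base change. As $T$ is separated, the fibre product of two charts over $T$ is therefore a chart. We write $(-)|_{U}$ for restriction to $\cX_{U}$.

Let $U=\Spec(B)$ be a chart, $I\subseteq A$ the ideal of $\cZ$, and $\widehat{B}$ the $\fa$-adic completion of $B$. The set $\V(I\cap B)$ is the closure of the image of $\V(I)$ in $U$, and this image is $\V(\fa B)$ by hypothesis. So $I\cap B$ and $\fa B$ have the same radical. Hence Theorem \ref{3.8} (i) identifies the formal modules on $\cX_{U}$ with the coherent sheaves on $\cX_{U}\otimes_{B}\widehat{B}$.

\begin{lemma} \label{4.1}
Let $E\in\Coh(\cX)$, and let $M$ be a formal module on $\cX$. For a chart $U=\Spec(B)$, set $H(U):=\Hom(E^{\wedge}|_{U},M|_{U})$. Then:
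\begin{enumerate}
\item[(i)] There is an $F\in\Coh(T)$ with isomorphisms $F(U)\otimes_{B}\widehat{B}\cong H(U)$, natural in the chart $U$.
\item[(ii)] If $M=P^{\wedge}$ with $P\in\Coh(\cX)$, then one can take $F=\pi_{\ast}\mathcal{H}om(E,P)$.
\item[(iii)] There is a morphism $(\pi^{\ast}F\otimes_{\mathcal{O}_{\cX}} E)^{\wedge}\rightarrow M$ whose image in $M_{1}$ contains, over each chart $U$, the image in $M_{1}|_{U}$ of every member of $H(U)$.
\end{enumerate}
\end{lemma}

\begin{prf}
(i): Write $M|_{U}$ as the completion of a coherent sheaf $P_{U}$ on $\cX_{U}\otimes_{B}\widehat{B}$. Then
\begin{equation} \label{eq:4.1.1}
H(U)=\Gamma\big(\cX_{U}\otimes_{B}\widehat{B},\ \mathcal{H}om(E|_{U}\otimes_{B}\widehat{B},P_{U})\big).
\end{equation}
This is a finitely generated $\widehat{B}$-module by Theorem \ref{2.1} (ii). Let $U'=\Spec(B')\rightarrow U$ be a morphism of charts. The map $\widehat{B}\rightarrow \widehat{B'}$ is flat, and $M|_{U'}$ is the completion of $P_{U}\otimes_{\widehat{B}}\widehat{B'}$. So flat base change in \eqref{eq:4.1.1} gives $H(U)\otimes_{\widehat{B}}\widehat{B'}\cong H(U')$. For each $j$, the modules $H(U)/\fa^{j}H(U)$ thus descend to a coherent sheaf on $T\otimes_{R}R/\fa^{j}$, and these sheaves form a compatible system. Let $F$ be its algebraization. Then
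$$F(U)\otimes_{B}\widehat{B}\cong\varprojlim_{j}H(U)/\fa^{j}H(U)\cong H(U).$$

(ii): The sheaf $\pi_{\ast}\mathcal{H}om(E,P)$ is coherent by Theorem \ref{2.1} (ii). Take $P_{U}=P|_{U}\otimes_{B}\widehat{B}$ in \eqref{eq:4.1.1}, and use the flatness of $B\rightarrow\widehat{B}$.

(iii): The maps $F(U)\rightarrow H(U)$ give evaluation morphisms $(F(U)\otimes_{B}E|_{U})^{\wedge}\rightarrow M|_{U}$. They are natural in $U$, so they glue. The image of $F(U)$ generates $H(U)$ over $\widehat{B}$, and $\widehat{B}$ acts on $M_{1}|_{U}$ through $B/\fa^{j}B$ for some $j$. This gives the claim about the images.
\end{prf}

\begin{lemma} \label{4.2}
Let $U$ be a chart and $E\in\Coh(\cX_{U})$. Then $E$ is a direct summand of $E'|_{U}$ for some $E'\in\Coh(\cX)$.
\end{lemma}

\begin{prf}
By Zariski's main theorem \cite[Th\'eor\`eme 16.5]{LMB}, the morphism $U\rightarrow T$ factors as an open immersion $U\rightarrow\overline{U}$ followed by a finite morphism $\overline{U}\rightarrow T$. Extend $E$ to a coherent sheaf $\overline{E}$ on $\cX\times_{T}\overline{U}$, using \cite[Corollaire 15.5]{LMB}. Let $E'$ be the direct image of $\overline{E}$ on $\cX$, which is coherent.

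The sheaf $E'|_{U}$ is obtained by pulling $\overline{E}$ back to $\cX\times_{T}\overline{U}\times_{T}U$, and then pushing forward to $\cX_{U}$. The graph $U\rightarrow \overline{U}\times_{T}U$ is a closed immersion, being a section of a separated morphism. It is also an open immersion, since the diagonal of the \'etale morphism $U\rightarrow T$ is one. This open and closed part of $\overline{U}\times_{T}U$ contributes the direct summand $E$.
\end{prf}

\begin{theorem} \label{4.3}
Under the hypotheses of Theorem \ref{1.6}, the stack $\cX$ is coherently complete along $\cZ$.
\end{theorem}

\begin{prf}
We check the hypotheses of Lemma \ref{2.3}. Let $E,P\in\Coh(\cX)$, and set $F:=\pi_{\ast}\mathcal{H}om(E,P)$. A morphism $E^{\wedge}\rightarrow P^{\wedge}$ is the same as a compatible family of morphisms over the charts. So Lemma \ref{4.1} (ii) and the theorem on formal functions on $T$ give
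$$\Hom(E^{\wedge},P^{\wedge})\cong\varprojlim_{j}\Gamma(T,F/\fa^{j}F)\cong\Gamma(T,F)=\Hom(E,P).$$
Thus completion is fully faithful.

Next, let $M$ be a formal module, and let $U_{1},\dots,U_{q}$ be charts covering $T$. Fix $l$, and write $U_{l}=\Spec(B)$ and $\cX_{U_{l}}=[\Spec(A)/\GL_{N}]$. Apply Lemma \ref{3.7} to $A\otimes_{B}\widehat{B}$. Since the representations $Q_{n}^{\ast}$ are defined over $\ZZ$, we get a surjection $E_{l}^{\wedge}\rightarrow M|_{U_{l}}$ with $E_{l}\in\Coh(\cX_{U_{l}})$. By Lemma \ref{4.2}, there is then a surjection $(E'_{l})^{\wedge}|_{U_{l}}\rightarrow M|_{U_{l}}$ with $E'_{l}\in\Coh(\cX)$. Lemma \ref{4.1} (iii), applied to $E'_{l}$, now provides an $F_{l}\in\Coh(T)$ and a morphism
$$(\pi^{\ast}F_{l}\otimes_{\mathcal{O}_{\cX}}E'_{l})^{\wedge}\longrightarrow M$$
which is surjective over $U_{l}$. The sum of these $q$ morphisms is surjective.
\end{prf}

As in the linearly reductive case \cite{AHR1}, Tannaka duality turns this into an existence theorem for morphisms.

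\begin{corollary} \label{4.4}
Under the hypotheses of Theorem \ref{1.6}, suppose that $R$ is excellent. Let $\cY$ be a noetherian algebraic stack with affine stabilizers. Then the functor
$$\Hom(\cX,\cY)\longrightarrow\varprojlim_{m}\Hom(\cX_{m},\cY)$$
is an equivalence.
\end{corollary}

\begin{prf}
By \cite[Theorem 1.1]{HR}, for every locally excellent algebraic stack $\mathcal{W}$, the groupoid $\Hom(\mathcal{W},\cY)$ is equivalent to the groupoid of right exact symmetric monoidal functors $\Coh(\cY)\rightarrow\Coh(\mathcal{W})$. This applies to $\cX$ and to each $\cX_{m}$. The equivalence $\Coh(\cX)\simeq\varprojlim\Coh(\cX_{m})$ of Theorem \ref{4.3} is symmetric monoidal, and cokernels in its target are formed termwise. The assertion follows.
\end{prf}

\begin{remark} \label{4.5}
We close with two comments on the scope of the results.
\begin{enumerate}
\item[(i)] Let $k=R$ be $\fa$-adically complete, and let $G$ act on a projective $R$-scheme $Y$ with a linearized ample line bundle. The quotient $T=Y^{ss}/\!\!/G$ is projective over $R$, and $[Y^{ss}/G]\rightarrow T$ has the form required in Theorem \ref{1.6} over the standard affine open subsets of $T$. So $[Y^{ss}/G]$ is coherently complete along $\fa$, and Question \ref{1.2} has an affirmative answer.
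\item[(ii)] Theorem \ref{1.5} contains the three cases of Theorem \ref{1.4}, and its proof uses none of them. It also allows mixed characteristic, invariant rings that are not local, and groups that are not smooth. The only results on reductive groups that enter, apart from the reduction to $\GL_{N}$, are those quoted in Theorem \ref{2.1}.
\end{enumerate}
\end{remark}

\begin{thebibliography}{AHR2}

\bibitem[Al]{Al}{J. Alper}, {\it Adequate moduli spaces and geometrically reductive group schemes}, Algebr. Geom., \textbf{1}(4), (2014), 489-531.

\bibitem[AHL]{AHL}{J. Alper, J. Hall and D.B. Lim}, {\it Coherently complete algebraic stacks in positive characteristic}, arXiv preprint, (2023).

\bibitem[AHR1]{AHR1}{J. Alper, J. Hall and D. Rydh}, {\it A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. (2), \textbf{191}(3), (2020), 675-738.

\bibitem[AHR2]{AHR2}{J. Alper, J. Hall and D. Rydh}, {\it The \'etale local structure of algebraic stacks}, arXiv:1912.06162.

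\bibitem[DFT]{DFT}{K. Divaani-Aazar, H. Faridian and M. Tousi}, {\it Stable under specialization sets and cofiniteness}, arXiv preprint, (2017).

\bibitem[FK]{FK}{V. Franjou and W. van der Kallen}, {\it Power reductivity over an arbitrary base}, Doc. Math., Extra volume for A.A. Suslin's sixtieth birthday, (2010), 171-195.

\bibitem[GZB]{GZB}{A. Geraschenko and D. Zureick-Brown}, {\it Formal GAGA for good moduli spaces}, Algebr. Geom., \textbf{2}(2), (2015), 214-230.

\bibitem[Gs]{Gs}{F.D. Grosshans}, {\it Contractions of the actions of reductive algebraic groups in arbitrary characteristic}, Invent. Math., \textbf{107}(1), (1992), 127-133.

\bibitem[Gr]{Gr}{A. Grothendieck}, {\it \'El\'ements de g\'eom\'etrie alg\'ebrique III: \'Etude cohomologique des faisceaux coh\'erents, I}, Publ. Math. Inst. Hautes \'Etudes Sci., \textbf{11}, (1961).

\bibitem[HR]{HR}{J. Hall and D. Rydh}, {\it Coherent Tannaka duality and algebraicity of Hom-stacks}, Algebra Number Theory, \textbf{13}(7), (2019), 1633-1675.

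\bibitem[HLP]{HLP}{D. Halpern-Leistner and A. Preygel}, {\it Mapping stacks and categorical notions of properness}, Compos. Math., \textbf{159}(3), (2023), 530-589.

\bibitem[Ha]{Ha}{R. Hartshorne}, {\it Affine duality and cofiniteness}, Invent. Math., \textbf{9}, (1969/1970), 145-164.

\bibitem[Ja]{Ja}{J.C. Jantzen}, {\it Representations of algebraic groups}, second edition, Mathematical Surveys and Monographs, \textbf{107}, American Mathematical Society, (2003).

\bibitem[Ka]{Ka}{W. van der Kallen}, {\it Good Grosshans filtration in a family}, in: Autour des sch\'emas en groupes, Vol. III, Panor. Synth\`eses, \textbf{47}, Soc. Math. France, (2015), 111-129.

\bibitem[Kn]{Kn}{D. Knutson}, {\it Algebraic spaces}, Lecture Notes in Mathematics, \textbf{203}, Springer, (1971).

\bibitem[LMB]{LMB}{G. Laumon and L. Moret-Bailly}, {\it Champs alg\'ebriques}, Ergeb. Math. Grenzgeb. (3), \textbf{39}, Springer, (2000).

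\bibitem[Me]{Me}{L. Melkersson}, {\it On asymptotic stability for sets of prime ideals connected with the powers of an ideal}, Math. Proc. Cambridge Philos. Soc., \textbf{107}(2), (1990), 267-271.

\bibitem[TK]{TK}{A. Touz\'e and W. van der Kallen}, {\it Bifunctor cohomology and cohomological finite generation for reductive groups}, Duke Math. J., \textbf{151}(2), (2010), 251-278.

\end{thebibliography}

\end{document}
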